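\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathbb A}
\newcommand{\So}{\mathcal S}
\newcommand{\bz}{\bar z}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}

\title[No local $C^{1,\alpha}$ isometric immersion]{A smooth metric with no local $C^{1,\alpha}$ isometric immersion for $\alpha>2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth Riemannian metric on $\R^2$ such that no neighborhood of the origin has an isometric immersion into $\R^3$ of class $C^{1,\alpha}$, for any $\alpha>2/3$. Thus the local existence statement of the Nash--Kuiper theorem fails throughout the range in which the Brouwer degree of the Gauss map is known to yield rigidity. The proof rests on an energy estimate for the Darboux equation across a change of type, which holds for solutions whose gradient is only H\"older continuous.
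\end{abstract}

\maketitle

\section{Introduction}
The Brouwer degree enters the theory of isometric immersions through the Gauss map. If $u$ is a smooth isometric immersion of a surface with Gauss curvature $K$ into $\R^3$, and $\nu$ is its normal, then
\begin{equation}\label{eq:deg}
\int_U\psi(\nu)K\,dA=\int_{\mathbf S^2}\psi(y)\deg(\nu,U,y)\,dy
\end{equation}
for suitable domains $U$ and test functions $\psi$. Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} showed that \eqref{eq:deg} persists for $u\in C^{1,\alpha}$ with $\alpha>2/3$. They deduced Borisov's theorem that such an immersion is locally convex where $K>0$. This application motivated the study of the degree of H\"older maps by Olbermann \cite{O} and De Lellis and Inauen \cite{DI}. For small $\alpha$ the picture is the opposite one. By the theorem of Nash and Kuiper \cite{Na,Ku} and its H\"older refinements \cite{CDS,CHI}, every smooth metric has local isometric immersions into $\R^3$ of class $C^{1,\alpha}$ for all $\alpha<1/3$.

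Rigidity for $\alpha>2/3$ restricts the shape of an immersion, but it leaves open whether one always exists locally. We show that it does not.

\begin{theorem}\label{thm:main}
There is a smooth Riemannian metric $g$ on $\R^2$, equal to the Euclidean metric to infinite order at the origin, with the following property. If $\alpha>2/3$ and $U$ is a neighborhood of the origin, then $(U,g)$ has no isometric immersion into $\R^3$ of class $C^{1,\alpha}$.
\end{theorem}

The obstruction comes from a small island of negative curvature surrounded by positive curvature. A height function $z$ of the immersion solves the Darboux equation. On the model island, $\det D^2z=x^2+y^2-\eta$. We compare $z$ with an analytic solution $\bz$, and test the equation for $\vp=z-\bz$ with
\begin{equation}\label{eq:mult}
\xi\cdot\nabla\vp-\tfrac13(\dv\xi)\,\vp,\qquad \xi=(x/8,\,y).
\end{equation}
This is a multiplier of the type introduced by Friedrichs and Morawetz for equations of mixed type \cite{F,Mo}, and it has three properties. First, it is an admissible test function for $\alpha>2/3$, for the same reason that \eqref{eq:deg} holds. Second, the factor $1/3$ makes the cubic terms containing $D^2\vp$ cancel, so we need no information on the second derivatives of $z$ in the island. Third, the remaining quadratic form is positive on both sides of the curve $K=0$. Since $\xi$ vanishes at the center of the island, a tiny bump in the metric at that point contributes very little energy to this estimate. On the other hand, the bump has to emit a wave along the characteristics, and this wave carries more energy than the estimate allows.

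The local isometric embedding problem goes back to Schlaefli. It is solvable for analytic metrics, and for smooth metrics under conditions on the zero set of $K$, see \cite{HH} and the references there. Pogorelov \cite{P} and Nadirashvili and Yuan \cite{NY} found metrics of class $C^{2,1}$ without local $C^2$ immersions. From these works we take the device of letting bad patches accumulate at a point. A smooth metric without \emph{smooth} local immersions was constructed recently in \cite{OA}. Theorem \ref{thm:main} lowers the regularity of the excluded immersions to $C^{1,\alpha}$, and its proof does not use \cite{OA}. To our knowledge, it gives the first local obstruction for smooth surfaces with an exponent $\alpha<1$.

Consequently, the supremum of those $\alpha$ for which every smooth surface has local $C^{1,\alpha}$ isometric immersions into $\R^3$ lies in $[1/3,2/3]$. We do not determine its value.

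Theorem \ref{thm:main} follows by scaling from a statement on a fixed square. Let $\Omega=(-1,1)^2$.

\begin{theorem}\label{thm:patch}
Let $2/3<\alpha<1$, let $m\geq5$ be an integer, and let $\e>0$. Then there is $\omega\in C_c^\infty((-2,2)^2)$ with $\|\omega\|_{C^{m-1}}<\e$ such that the metric $e^{2\omega}(dx_1^2+dx_2^2)$ on $\overline\Omega$ has no isometric immersion $u$ into $\R^3$ with $[Du]_\alpha\leq1/100$.
\end{theorem}

The paper is organized as follows. Section \ref{sec:prelim} collects facts on positively curved surfaces, the Darboux equation, the multiplier \eqref{eq:mult}, and a degenerate Monge--Amp\`ere equation. Section \ref{sec:main} derives Theorem \ref{thm:main} from Theorem \ref{thm:patch}. The latter is proved in Section \ref{sec:patch} from three lemmas, whose proofs are in Section \ref{sec:lemmas}.

\subsection*{Notation}
We write $[\,\cdot\,]_\alpha$ for the H\"older seminorm and $B_r$ for the disc of radius $r$ about $0$. Symmetric matrices are identified with bilinear forms, and $\cof$ is the cofactor matrix. For $2\times2$ symmetric matrices, $\cof$ is linear and order preserving, and $\cof M(p,p)=M(p^\perp,p^\perp)$. We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. The dependence of the constants is specified where needed.

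\section{Preliminaries}\label{sec:prelim}

\subsection{Positive curvature}
We use the degree formula through the following consequence.

\begin{theorem}[\cite{CDS}]\label{thm:cds}
Let $g$ be a smooth metric with $K>0$ on a planar domain, and let $u\in C^{1,\alpha}$, $\alpha>2/3$, be an isometric immersion into $\R^3$. Then $u\in C^2$, and its second fundamental form is definite.
\end{theorem}

In \cite{CDS} the image is shown to be locally a uniformly convex graph of class $C^{2,\beta}$. The map $u$ is then $C^2$ by the regularity of isometries \cite{CH}.

\subsection{The Darboux equation}
Let $u$ be a smooth isometric immersion, $n$ a unit vector, and $z=n\cdot u+\text{const}$. Then
\begin{equation}\label{eq:D}
\det(D^2z-\Gamma\cdot\nabla z)=f\,\big(1-G(\nabla z,\nabla z)\big),
\end{equation}
where $\Gamma$ denotes the Christoffel symbols, $f=K\det g$ and $G=g^{-1}$. The function $X\mapsto z(p+AX)/h$ solves an equation of the same form. Its coefficients are
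\begin{equation}\label{eq:scale}
A^{-1}\Gamma(A\,\cdot,A\,\cdot),\qquad h^{-2}(\det A)^2f,\qquad h^2A^{-1}GA^{-T},
\end{equation}
evaluated at $p+AX$. By the identity $2z_iz_{jk}=\partial_j(z_iz_k)+\partial_k(z_iz_j)-\partial_i(z_jz_k)$, equation \eqref{eq:D} can be written as
\begin{equation}\label{eq:N}
\N(z,z):=\det D^2z+\dv P(\nabla z,\nabla z)+S(\nabla z,\nabla z)=f.
\end{equation}
Here $P$ and $S$ are symmetric bilinear forms, $P$ is vector valued and linear in $\Gamma$ with constant coefficients, and $|S|\lesssim|\nabla\Gamma|+|\Gamma|^2+|f||G|$. We also write $\N$ for the associated symmetric bilinear operator. Since
\[
\det D^2z=-\tfrac12\dv\dv\cof(\nabla z\otimes\nabla z),
\]
equation \eqref{eq:N} makes sense for $z\in C^1$. Weak solutions of the Darboux equation are studied in \cite{CHI2}. We need only the next lemma, which relies on the commutator estimate of \cite{CET,CDS}. A subscript $\e$ denotes mollification.

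\begin{lemma}\label{lem:weak}
Let $g$ be smooth and let $u\in C^{1,\alpha}$, $2/3<\alpha<1$, be an isometric immersion. Then $z$ satisfies \eqref{eq:N} in the sense of distributions. Moreover, let $\psi^\e$ be uniformly bounded test functions, supported in a fixed compact set, with $|D^j\psi^\e|\lesssim\e^{\alpha-j}$ for $j=1,2$. Then
\[
\int\big(\N(z_\e,z_\e)-f\big)\psi^\e\to0\quad\text{as }\e\to0.
\]
\end{lemma}
\begin{proof}
For $a,b\in C^{0,\alpha}$ one has $\|(ab)_\e-a_\e b_\e\|_{C^j}\lesssim\e^{2\alpha-j}$. Hence the metrics induced by $u_\e$ converge to $g$ locally in $C^{1,\beta}$ for every $\beta<2\alpha-1$. Their Christoffel symbols converge in $C^{0,\beta}$, and their curvatures in the H\"older--Zygmund space $C^{\beta-1}$. Also $\nabla z_\e\to\nabla z$ in $C^{0,\gamma}$ for every $\gamma<\alpha$. We can choose $\beta<\gamma$ with $\beta+\gamma>1$. Multiplication is then continuous on $C^{\beta-1}\times C^{0,\gamma}$ and on $C^{\gamma-1}\times C^{0,\beta}$. So we may pass to the limit in the equation \eqref{eq:D} satisfied by $z_\e$.

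The commutator estimate also gives
\[
\N(z_\e,z_\e)-f=\dv\dv O(\e^{2\alpha})+\dv O(\e)+o(1).
\]
Thus the integral in the statement is $O(\e^{3\alpha-2}+\e^\alpha)+o(1)$.
\end{proof}

\subsection{A cancellation}
For a vector field $\xi=(\xi^1,\xi^2)$ let
\[
\Pi\xi=\big(\xi^1_{yy},\ \xi^2_{yy}-2\xi^1_{xy},\ \xi^1_{xx}-2\xi^2_{xy},\ \xi^2_{xx}\big).
\]
This vanishes for linear fields and for $(x^2,xy)$.

\begin{lemma}\label{lem:cubic}
Let $\xi$ be smooth with compact support. There is a function $\tau$, linear in $P\otimes\xi$ with constant coefficients, such that with $c=-\frac13\dv\xi+\tau$ every smooth $\vp$ satisfies
\[
\Big|\int(\xi\cdot\nabla\vp+c\vp)\,\N(\vp,\vp)\Big|\lesssim\int\Theta_1|\nabla\vp|^3+\Theta_2|\vp||\nabla\vp|^2,
\]
where
\begin{align*}
\Theta_1&=|\Pi\xi|+(|\nabla P|+|S|)|\xi|+|P|(|\nabla\xi|+|c|),\\
\Theta_2&=|D^2c|+|P||\nabla c|+|S||c|.
\end{align*}
\end{lemma}
\begin{proof}
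Put $T=\cof D^2\vp(\nabla\vp,\nabla\vp)$, $U=\partial_y(\vp_x^2\vp_y)$ and $V=\partial_x(\vp_x\vp_y^2)$. Then
\begin{equation}\label{eq:TUV}
\begin{gathered}
3\vp_x^2\vp_{yy}=T+2U-V,\qquad 3\vp_y^2\vp_{xx}=T+2V-U,\\
6\vp_x\vp_y\vp_{xy}=U+V-T.
\end{gathered}
\end{equation}
The other monomials $\vp_i\vp_j\vp_{kl}$ are divergences of cubic expressions in $\nabla\vp$. Integration by parts gives
\begin{align*}
\int c\vp\det D^2\vp&=-\frac12\int cT-\frac12\int\vp\,\cof D^2c\,(\nabla\vp,\nabla\vp),\\
\int(\xi\cdot\nabla\vp)\det D^2\vp&=-\frac12\int\vp_x^2(\xi^1_x\vp_{yy}-\xi^1_y\vp_{xy})+\vp_y^2(\xi^2_y\vp_{xx}-\xi^2_x\vp_{xy})\\
&=-\frac16\int(\dv\xi)T-\frac16\int\Pi\xi\cdot(\vp_x^3,\vp_x^2\vp_y,\vp_x\vp_y^2,\vp_y^3).
\end{align*}
The term $\dv P$ contributes $-\int P(\nabla\vp,\nabla\vp)\cdot\nabla(\xi\cdot\nabla\vp+c\vp)$. By \eqref{eq:TUV}, the part of this integral that contains $D^2\vp$ equals
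\[
\frac12\int\tau T+O\Big(\int|\nabla(P\otimes\xi)||\nabla\vp|^3\Big)
\]
for a suitable $\tau$. With the stated choice of $c$ the terms containing $T$ cancel. All remaining terms obey the claimed bound.
\end{proof}

\subsection{A degenerate Monge--Amp\`ere equation}
The next lemma is known, compare \cite{Gu}. We recall the argument.

\begin{lemma}\label{lem:MA}
Let $\Sigma\subset\R^2$ be open, bounded and convex, and let $\lambda>0$. Let $v\in C(\overline\Sigma)$ be a convex Alexandrov solution of $\det D^2v=\lambda x^2$ with $v=1$ on $\partial\Sigma$. Then $v$ is smooth in $\Sigma$, and $v_{yy}>0$.
\end{lemma}
\begin{proof}
The measure $x^2\,dx\,dy$ is doubling on convex sets, so $v$ is strictly convex and $C^1$ by Caffarelli's theorem \cite{Ca}. It is smooth for $x\neq0$ by the standard theory. The partial Legendre transform $v^*(x,s)=sy-v(x,y)$, $s=v_y$, is $C^1$ and solves $v^*_{xx}+\lambda x^2v^*_{ss}=0$ for $x\ne0$. Hence it is a weak solution across $x=0$, and it is smooth by H\"ormander's theorem \cite{Ho}. The function $v^*_{ss}\geq0$ solves the same equation and is not identically zero. It is positive by Bony's maximum principle \cite{Bo}. Transforming back proves the lemma.
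\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
For $j\geq4$ let $r_j=2^{-j-4}$ and $p_j=(2^{-j},0)$. Let $\omega_j$ be given by Theorem \ref{thm:patch} with $\alpha_j=\frac23+\frac1j$, $m=j+1$ and $\e=r_j^{2j}$. The functions $\omega_j((\cdot-p_j)/r_j)$ have disjoint supports. Their sum $\omega$ is smooth and vanishes to infinite order at $0$. Set $g=e^{2\omega}(dx_1^2+dx_2^2)$.

Suppose that $u\in C^{1,\alpha}$, $2/3<\alpha\leq1$, is an isometric immersion of a neighborhood of $0$. For large $j$ we have $\alpha_j<\alpha$, and $u_j=r_j^{-1}u(p_j+r_j\,\cdot)$ is an isometric immersion of $(\overline\Omega,e^{2\omega_j}(dx_1^2+dx_2^2))$. Since $[Du_j]_{\alpha_j}\lesssim r_j^\alpha\to0$, this contradicts the choice of $\omega_j$. \qed

\section{Proof of Theorem \ref{thm:patch}}\label{sec:patch}
Fix $\alpha$ and $m$, and put $N=80m$. The metric is built in three steps. In the first, the curvature is nonnegative and vanishes on two lines. In the second, we create nondegenerate minima of the curvature at finitely many points of these lines. In the third, we lower these minima to produce islands, and add a bump at the center of each.

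\subsection{The metrics}
Choose $\omega_0\in C_c^\infty((-2,2)^2)$ with
\[
\omega_0=-\kappa x_1^4x_2^4\quad\text{near }\overline\Omega,
\]
where $\kappa>0$ is so small that $\|\omega_0\|_{C^{m-1}}<\min(\e,1/100)/2$. The curvature of a conformal metric is $K=-e^{-2\omega}\Delta\omega$, and
\[
-\Delta\omega_0=12\kappa x_1^2x_2^2(x_1^2+x_2^2)\quad\text{in }\Omega.
\]
The two coordinate axes are geodesics, by symmetry.

Let $\mathcal P\subset\Omega\setminus\{0\}$ be a finite set of points on the axes, to be chosen later. For $p\in\mathcal P$ let $t_p$ be the coordinate along the axis through $p$, with $t_p(p)=0$. Let $\chi_p$ be cutoff functions with disjoint supports in $\Omega$ and $\chi_p=1$ near $p$. Fix an even function $0\leq\beta\in C_c^\infty(B_1)$, $\beta\not\equiv0$. For small $\mu,\delta\geq0$ put $\eta=\delta^{1/16}$ and
\begin{equation}\label{eq:omega}
\omega_{\mu,\delta}=\omega_0+\sum_{p\in\mathcal P}\chi_p\Big(-\mu t_p^4+\frac\eta4|\cdot-p|^2+\delta^m\beta\Big(\frac{\cdot-p}\delta\Big)\Big).
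\end{equation}
We call the last term the \emph{bump}; it is absent if $\delta=0$. As $\mu,\delta\to0$ we have $\omega_{\mu,\delta}\to\omega_0$ in $C^{m-1}$.

Let $\So_{\mu,\delta}$ be the set of isometric immersions $u$ of $(\overline\Omega,e^{2\omega_{\mu,\delta}}(dx_1^2+dx_2^2))$ with $u(0)=0$ and $[Du]_\alpha\leq1/100$. If $(\mu_j,\delta_j)\to(\mu,\delta)$ and $u_j\in\So_{\mu_j,\delta_j}$, then a subsequence converges in $C^1$ to an element of $\So_{\mu,\delta}$. We have to show that $\So_{\mu,\delta}$ is empty for some small $\mu,\delta$.

\subsection{Comparison solutions}
A \emph{chart} at a point $p\neq0$ of an axis consists of a number $h>0$, a unit vector $n\in\R^3$, and an invertible matrix $A$ that maps $\{x=0\}$ to this axis. In the chart we write $X=(x,y)$, and we associate to $u$ the function
\[
z(X)=h^{-1}n\cdot\big(u(p+AX)-u(p)\big).
\]
It solves \eqref{eq:N} with the coefficients \eqref{eq:scale}, which we again call $\Gamma,f,G$.

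Let $B\geq1$. The chart is \emph{$B$-controlled} if, for the metric given by $\omega_0$, we have $\Gamma=x^3\Gamma_0$ and $f=x^2f_0$, where $\Gamma_0$, $f_0$, $1/f_0$ and $8B^3G$ are holomorphic and bounded by $B$ on the complex ball of radius $1/B$. We use only $B$-controlled charts, and only immersions with $n\cdot\nu\neq0$ everywhere.

Near $p\in\mathcal P$, the function \eqref{eq:omega} without the bump is a polynomial. Let $a$ be a pair of polynomials in $y$ of degree at most $N$. We measure $a$ by the Euclidean norm of its derivatives at $0$. Let $\bz_a$ be the solution of \eqref{eq:D}, \emph{for the metric without the bump}, with Cauchy data $(\bz_a,\partial_x\bz_a)=a$ on $\{x=0\}$. We fix $a_0$ with $|a_0|\leq B$ and $\partial_y^2\bz_{a_0}(0)\geq1/B$, and consider parameters with
\begin{equation}\label{eq:par}
|a-a_0|\leq1/(2B).
\end{equation}
By the Cauchy--Kovalevskaya theorem, $\bz_a$ exists on a uniform neighborhood of $0$, with uniform analytic bounds. It depends analytically on $a$ and continuously on the coefficients. Also $G(\nabla\bz_a,\nabla\bz_a)\leq1/2$ at $0$.

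For $\bz=\bz_a$ we set
\[
H=D^2\bz,\quad d=\det H,\quad s=\bz_y-\bz_y(0),\quad\sigma=H_{xy}/H_{yy},\quad E=\partial_x-\sigma\partial_y.
\]
Then $(x,s)$ are coordinates near $0$, in which $E$ is the derivative with respect to $x$, and
\begin{equation}\label{eq:cofH}
\cof H=H_{yy}\,E\otimes E+\frac d{H_{yy}}\,\partial_y\otimes\partial_y.
\end{equation}
The natural boxes and the natural gradient are
\begin{gather*}
Q_r=Q_r(a)=\{|x|<r,\ |s|<r^2\},\\
\D\vp=(E\vp,\ k\vp_y),\qquad k=(x^2+\mu y^2+\eta)^{1/2}.
\end{gather*}
Note that $k|\nabla\vp|\lesssim|\D\vp|$.

\begin{definition}
An immersion $u\in\So_{\mu,\delta}$ is \emph{$(r,a)$-regular} in a chart if
\[
|\nabla z|<B\ \text{ on }\overline{Q_r(a)},\qquad\|z-\bz_a\|_{L^2(Q_r(a))}<r^{N+2}.
\]
\end{definition}
For a fixed chart and fixed $r,a$, this is an open condition on $(u,\mu,\delta)$, with the $C^1$ topology for $u$.

\subsection{Three lemmas}
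The first lemma provides a starting point.

\begin{lemma}\label{lem:start}
For every $u\in\So_{0,0}$ there are $p$, $B$ and $a_0$ as above with the following property. For every sufficiently small $r$ there is a $B$-controlled chart at $p$ in which $u$ is $(r,a_0)$-regular.
\end{lemma}

The other two lemmas cover three cases, which differ in the dependence of the constants.
\begin{itemize}
\item[(A)] $\mu=\delta=0$. Constants depend only on $B$ and $m$.
\item[(B)] $0<\mu\leq1$ and $\delta=0$. Constants may also depend on the chart and on $\chi_p$, but not on $\mu$.
\item[(C)] $0<\mu\leq\mu_0$ and $0<\eta\leq r^5$, where $\mu_0>0$ is a small number depending on the chart. Constants may in addition depend on $\mu$ and $\alpha$, but not on $\delta$.
\end{itemize}

\begin{lemma}\label{lem:energy}
In each case there are $r_0>0$ and $C$ such that the following holds. If $r\leq r_0$, $a$ satisfies \eqref{eq:par}, and $u$ is $(r,a)$-regular, then $\vp=z-\bz_a$ satisfies
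\begin{gather}
|\vp|+|\nabla\vp|\leq r^{20}\quad\text{on }Q_{3r/4},\label{eq:sup}\\
\|\D\vp\|_{L^2(Q_{r/4})}\leq C\big(r^{N+1}+\delta^{m-1/8}\big).\label{eq:energy}
\end{gather}
\end{lemma}

\begin{lemma}\label{lem:improve}
In each case there are $r_0>0$, $\theta\in(0,1)$ and $C$ such that the following holds. If $r\leq r_0$, $\delta^{m-1/8}\leq r^{N+1}$, $a$ satisfies \eqref{eq:par}, and $u$ is $(r,a)$-regular, then $u$ is $(\theta r,a')$-regular for some $a'$ with $|a'-a|\leq Cr^{1/2}$.
\end{lemma}

When Lemma \ref{lem:improve} is iterated from a scale $r$, the total change of the parameter is $O(r^{1/2})$. We decrease $r_0$ so that it is less than $1/(8B)$. Then \eqref{eq:par} is preserved during three successive iterations, one for each case.

We also record the equation for $\vp$. From \eqref{eq:omega} we read off, near $0$,
\begin{equation}\label{eq:coeff}
|\Gamma|\lesssim|X|k^2,\qquad|\nabla\Gamma|+|f|\lesssim k^2,\qquad|D^2\Gamma|+|\nabla f|\lesssim k,
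\end{equation}
with or without the bump. Hence $|P|\lesssim|X|k^2$, $|\nabla P|+|S|\lesssim k^2$ and $|D^2P|\lesssim k$. We have
\begin{equation}\label{eq:phi}
L\vp+\N(\vp,\vp)=R,\qquad L\vp:=2\N(\bz,\vp)=\dv(\A\nabla\vp)+b\cdot\nabla\vp,
\end{equation}
where $\A$ is symmetric and
\begin{equation}\label{eq:A}
|\A-\cof H|\lesssim|X|k^2,\qquad|\nabla(\A-\cof H)|+|b|\lesssim k^2.
\end{equation}
The right hand side $R=f-\N(\bz,\bz)$ vanishes if $\delta=0$. If $\delta>0$, it is supported in $B_{C\delta}$. In \eqref{eq:D}, second derivatives of $\omega$ occur only in $f$. Therefore
\begin{equation}\label{eq:R}
R=-w_0\,\Delta\big[\delta^m\beta((\cdot-p)/\delta)\big]+O(\delta^{m-1}),
\end{equation}
where $w_0\asymp1$ is a constant and $\Delta$ is the Laplacian in the coordinates $(x_1,x_2)$.

\begin{proof}[Proof of Theorem \ref{thm:patch}]
\emph{Step 1: Choice of $\mathcal P$.} For $u\in\So_{0,0}$, Lemma \ref{lem:start} gives a chart in which $u$ is $(r,a_0)$-regular, with $r$ below the threshold $r_0$ of case (A). The same holds for all elements of $\So_{0,0}$ near $u$. By Lemma \ref{lem:improve} these are regular in this chart at arbitrarily small scales. By compactness, there are finitely many charts such that every element of $\So_{0,0}$ is regular at arbitrarily small scales in one of them. Let $\mathcal P$ be the set of their base points, and fix the functions $\chi_p$.

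\emph{Step 2: Choice of $\mu$.} For all small $\mu>0$, every element of $\So_{\mu,0}$ is regular at arbitrarily small scales in one of these charts. Otherwise there are counterexamples $u_j$ with $\mu_j\to0$, converging to some $u\in\So_{0,0}$. In one of the charts, $u$ is $(r,a)$-regular with $r$ below the threshold of case (B). By openness, so is $u_j$ for large $j$, and Lemma \ref{lem:improve} gives a contradiction. We fix such a $\mu$, as small as required by $\e$ and by case (C).

\emph{Step 3: An upper bound.} Suppose that there are $u_\delta\in\So_{\mu,\delta}$ for a sequence $\delta\to0$. A subsequence converges to an element of $\So_{\mu,0}$. Hence, in one of the charts, $u_\delta$ is regular at a fixed scale below the threshold of case (C), for all small $\delta$. We apply Lemma \ref{lem:improve} until we first reach a scale $r$ with $r^{N+1}<\delta^{m-1/8}$. Since $N=80m$, all the scales involved are at least $\delta^{1/80}=\eta^{1/5}$ if $\delta$ is small, so we remain in case (C). At the final scale, \eqref{eq:energy} and $k\geq\eta^{1/2}=\delta^{1/32}$ give
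\begin{equation}\label{eq:upper}
\|\nabla\vp\|_{L^2(Q_{r/4})}\lesssim\delta^{m-5/32}.
\end{equation}

\emph{Step 4: A lower bound.} By \eqref{eq:A} we have $\A(0)=\cof H(0)$. Its determinant is negative by \eqref{eq:D}, since $\Gamma(0)=0$ and the curvature at $p$ is negative. Choose orthonormal linear coordinates $(\zeta_1,\zeta_2)$ in the chart with $\A^{11}(0)=0$. Let
\[
\psi=\psi_1(\zeta_1/\delta)\,\psi_2(\zeta_2/\sqrt\delta),
\]
where $\psi_1,\psi_2\in C_c^\infty(\R)$ are fixed functions such that $\psi=\zeta_1^2/\delta^2$ on the support of the bump. For small $\delta$ the support of $\psi$ lies in $Q_{r/4}$, and
\[
\|\nabla\psi\|_{L^2}\lesssim\delta^{-1/4},\qquad\|\psi\|_{L^2}+\|\partial_2\psi\|_{L^2}\lesssim\delta^{1/4},\qquad|D^2\psi|\lesssim\delta^{-2}.
\]
We test \eqref{eq:phi} with $\psi$. On the support of $\psi$ we have $\A=\A(0)+O(\sqrt\delta)$. Moreover,
\[
\int\A(0)(\nabla\vp,\nabla\psi)=\int\big(2\A^{12}(0)\,\partial_1\vp+\A^{22}(0)\,\partial_2\vp\big)\,\partial_2\psi.
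\]
Hence, by \eqref{eq:upper},
\[
\Big|\int R\psi\Big|\lesssim\delta^{1/4}\|\nabla\vp\|_{L^2(Q_{r/4})}+\delta^{-2}\|\nabla\vp\|^2_{L^2(Q_{r/4})}\lesssim\delta^{m+3/32}.
\]
On the other hand, $\Delta\psi$ is a positive constant times $\delta^{-2}$ on the support of the bump. Integrating by parts in \eqref{eq:R} gives $|\int R\psi|\gtrsim\delta^m$. This is a contradiction for small $\delta$.
\end{proof}

\section{Proof of Lemmas used in Section \ref{sec:patch}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:start}]
Since $[Du]_\alpha\leq1/100$, the normal $\nu$ is almost constant, and the surface is a graph over each of its tangent planes.

\emph{Step 1: A point of strict convexity.} By Theorem \ref{thm:cds}, $u$ is $C^2$ in each open quadrant, and along geodesics there we have $(u\circ\gamma)''=\mathrm{II}(\gamma',\gamma')\nu$ with $\mathrm{II}$ definite. Choose the sign of $\nu$ so that $\mathrm{II}>0$ in the first quadrant. Whenever $n\cdot\nu>0$, the function $n\cdot u$ is then convex along geodesics in the closed quadrant.

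Let $z_0=\nu(0)\cdot u$. It is nonnegative in the quadrant near $0$. If it vanished near $0$ on both sides of the quadrant, then it would vanish on a geodesic triangle, which contradicts $\mathrm{II}>0$. By symmetry we may assume that $z_0$ is not affine near $0$ on $\{x_1=0,\ x_2>0\}$. Then $\mathrm{II}>0$ also in the other quadrant adjacent to this half-axis. As $z_0$ is convex and $C^1$ on the half-axis, there is a point $p$ on it that lies in no nondegenerate interval on which $z_0$ is affine.

Put $n=\nu(p)$ and $\tilde z=n\cdot(u-u(p))$. Near $p$, the functions $\tilde z$ and $2\tilde z-z_0$ are convex along geodesics. If $\tilde z$ vanished at a point $q\neq p$ near $p$, it would vanish on the geodesic from $p$ to $q$. Since $\mathrm{II}>0$ off the axis, this geodesic would lie on the axis, and $z_0$ would be both convex and concave on it. Hence $\tilde z>0$ in a punctured neighborhood of $p$.

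\emph{Step 2: Sections.} Write $u-u(p)=(\Phi,v\circ\Phi)$ in the orthonormal frame $(\partial_1u,\partial_2u,\nu)(p)$. The function $v$ is $C^{1,\alpha}$, and $D^2v>0$ off the $C^1$ curve that is the image of the axis. So $v$ is convex near $0$. Since $\alpha>1/2$, the image of this curve under $\nabla v$ is a null set. Thus
\[
\det D^2v=(K\circ\Phi^{-1})(1+|\nabla v|^2)^2
\]
in the sense of Alexandrov.

The sections $\Sigma_h=\{v<h\}$ shrink to $0$ as $h\to0$. Let $\ell$ be the diameter and $w$ the width of $\Sigma_h$. Then $h\lesssim w^{1+\alpha}$. By John's lemma there is a matrix $A$ such that $A^{-1}\Sigma_h$ lies between two concentric discs of radii $1$ and $2$. We have $|A|\asymp\ell$ and $|A^{-1}|\asymp1/w$. After a rotation, the first component of $AX$ is $lx$ for some number $l$ with $w\lesssim l\lesssim\ell$.

Let $\Phi(q)\in\Sigma_h$, and let $\gamma:[0,1]\to\Omega$ be the geodesic from $p$ to $q$. Its image under $\Phi$ stays in $\Sigma_h$. If $q$ is off the axis, then
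\[
(\Phi\circ\gamma)''=-(\tilde z\circ\gamma)''\,\nabla v,\qquad(\tilde z\circ\gamma)''\geq0.
\]
Integrating twice, and using continuity for $q$ on the axis, we get
\begin{equation}\label{eq:link}
|\Phi(q)-\exp_p^{-1}q|\leq h\sup_{\Sigma_h}|\nabla v|=o(w).
\end{equation}
In normal coordinates $Y$ at $p$ the axis is $\{Y_1=0\}$, and $K=c_pY_1^2(1+O(|Y|))$ with $c_p>0$. Hence $v_h(X)=v(AX)/h$ satisfies
\[
\det D^2v_h=\lambda_h\,(x^2+o(1))\ \text{ in }A^{-1}\Sigma_h,\qquad\lambda_h=c_pl^2(\det A)^2/h^2.
\]
Also $v_h=1$ on the boundary and $\min v_h=v_h(0)=0$. Alexandrov's maximum principle bounds $\lambda_h$ from below. The interior gradient estimate for convex functions bounds it from above. Thus $h\asymp l\ell w$, and so
\begin{equation}\label{eq:small}
l^3\ell^2\lesssim w^{2\alpha}=o(w).
\end{equation}
Alexandrov's estimate also gives a uniform modulus of continuity for $v_h$ up to the boundary. Along a subsequence, $\lambda_h\to\lambda>0$ and $v_h\to v_\infty$, where $v_\infty$ is as in Lemma \ref{lem:MA} and $0$ is an interior point of its domain.

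\emph{Step 3: The chart.} Consider the chart $(h,n,A)$. On the geodesics of Step 2 we have $|x_1|\lesssim l$, so the Christoffel symbols there are $O(l^3)$. By \eqref{eq:small}, this gives $|\exp_p^{-1}q-(q-p)|=o(w)$. With \eqref{eq:link} we conclude that $z\to v_\infty$ uniformly on a fixed disc about $0$.

The coefficients \eqref{eq:scale} are $\Gamma=x^3\Gamma_0$, $f=x^2f_0$ and $G$. On bounded complex sets,
\[
\Gamma_0=O(l^3\ell^2/w)\to0,\qquad f_0\to\lambda,\qquad G=O(h^2/w^2)\to0.
\]
On the fixed disc, $z$ takes values in $[0,1]$ and is convex along the geodesics of $\Gamma$. So $\nabla z$ is uniformly bounded on a smaller disc.

Let $a_0$ be the Taylor polynomials of degree $N$ of the Cauchy data of $v_\infty$. For $B$ large and $h$ small, the charts are $B$-controlled, and $a_0$ is admissible by Lemma \ref{lem:MA}. As $h\to0$, the function $\bz_{a_0}$ converges to the solution of $\det D^2\bz=\lambda x^2$ with data $a_0$. This solution differs from $v_\infty$ by $O(|X|^{N+1})$, hence by $O(r^{N+5/2})$ in $L^2(Q_r)$. For every small $r$, it follows that $u$ is $(r,a_0)$-regular once $h$ is small enough.
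\end{proof}

In the remaining proofs $r$ is always small. On $Q_r$ we have $|X|+k\lesssim r$. An \emph{adapted} function is one of the form $\chi=\hat\chi(x/r,s/r^2)$, where $\hat\chi$ is a fixed test function that is independent of its first variable when that variable is near $0$. Such a function satisfies
\begin{equation}\label{eq:adapt}
|\D\chi|\lesssim k/r^2\lesssim1/r,\qquad|\nabla^\perp\chi\cdot\nabla\vp|\lesssim r^{-2}|\D\vp|,
\end{equation}
because $\nabla^\perp s=\pm H_{yy}E$. The equation \eqref{eq:D} for $\bz$ and \eqref{eq:coeff} give
\begin{equation}\label{eq:d}
d=w_1\big(w_2x^2+12\mu t^2-\eta\big)+\varrho,\qquad|\varrho|\lesssim|X|k^2,\quad|\nabla\varrho|\lesssim k^2.
\end{equation}
Here $w_1$ and $w_2$ are positive analytic functions, and $t$ is $t_p$ in the chart, a linear function with $\partial_yt\neq0$. In case (A) only the product $w_1w_2$ matters, and it is controlled by $B$.

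\begin{proof}[Proof of Lemma \ref{lem:energy}]
\emph{Step 1: Convexity and the bound \eqref{eq:sup}.} Let $Q^+=Q_r$ in cases (A) and (B), and $Q^+=Q_r\setminus\overline{Q_{r/8}}$ in case (C). In case (C) we have $k^2\gtrsim\mu|X|^2\gtrsim r^4$ on $Q^+$, which is much larger than $\eta$. So in all cases $f\gtrsim k^2$ and $d\gtrsim k^2$ on $Q^+$.

By Theorem \ref{thm:cds}, the matrix $D^2z-\Gamma\cdot\nabla z$ is definite on each component of $Q^+\cap\{k>0\}$. If it were negative definite, then $\vp_{yy}\leq-1/(4B)$ on a disc of radius comparable to $r^2$. This is incompatible with $\|\vp\|_{L^2(Q_r)}<r^{N+2}$. Since $z\in C^1$, the set $\{k=0\}$ makes no contribution to $D^2z$, and we get
\begin{equation}\label{eq:convex}
D^2z\geq-Crk^2I\quad\text{in }Q^+
\end{equation}
in the sense of distributions.

In cases (A) and (B) it follows that $D^2\vp\geq-CI$ in $Q_r$. In case (C) we have $[\nabla\vp]_\alpha\leq C$. In either situation, interpolation on discs of radius $\rho=r^{40}$ gives
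\[
|\vp|+|\nabla\vp|\lesssim\rho^{-2}\|\vp\|_{L^2(Q_r)}+\rho^{2/3}\quad\text{on }Q_{3r/4}.
\]
This proves \eqref{eq:sup}.

In the next two steps we compute as if $z$ were smooth. To justify this, replace $z$ by $z_\e$. By Lemma \ref{lem:weak}, the error made in the equation tends to zero when tested against the multipliers used below. The final inequalities contain only $\vp$ and $\nabla\vp$, so they pass to the limit.

\emph{Step 2: The elliptic region.} Let $\chi=\chi_0^2$, where $\chi_0$ is adapted and supported in $Q^+\cap Q_{3r/4}$. There $R=0$, so $\N(z+\bz,\vp)=0$. We write this as
\[
\dv(\mathbb M\nabla\vp+V)+W=0,\qquad\mathbb M=\cof\big(H+\tfrac12D^2\vp\big)+Crk^2I,
\]
where $|V|\lesssim rk^2|\nabla\vp|$ and $|W|\lesssim k^2|\nabla\vp|$. By \eqref{eq:convex} we have $\mathbb M\geq\frac12\cof H$, and so $\mathbb M(\nabla\vp,\nabla\vp)\gtrsim|\D\vp|^2$. Testing with $\chi^2\vp$, and using the Cauchy--Schwarz inequality for $\mathbb M$ and \eqref{eq:adapt}, we obtain
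\[
\int\chi^2|\D\vp|^2\leq Cr^{-2}\int_{Q_r}\vp^2+C\Big|\int\vp^2D^2\vp(\nabla^\perp\chi,\nabla^\perp\chi)\Big|.
\]
With the divergence free field $Z=\nabla^\perp\chi$, the last integral equals
\[
-2\int\vp\,(Z\cdot\nabla\vp)^2+\frac13\int\vp^3\dv\big((Z\cdot\nabla)Z\big).
\]
By \eqref{eq:adapt} and \eqref{eq:sup}, this is at most $C\int_{Q_r}(\chi|\vp||\D\vp|+\vp^2)$ in absolute value. Hence
\begin{equation}\label{eq:ell}
\int\chi^2|\D\vp|^2\lesssim r^{-2}\int_{Q_r}\vp^2\leq r^{2N+2}.
\end{equation}
This proves the lemma in cases (A) and (B). In case (C) it gives
\begin{equation}\label{eq:ann}
\|\D\vp\|_{L^2(Q_{r/2}\setminus Q_{r/4})}\lesssim r^{N+1}.
\end{equation}

\emph{Step 3: The island.} We are in case (C). Replacing $y$ by $y+\sigma(0)x$, we may assume $\sigma(0)=0$. This leaves $E$ and $\partial_y$ unchanged, and changes $k$ by a bounded factor. Now $|y|\lesssim r^2$ on $Q_r$. By \eqref{eq:d}, both $d(0)$ and $\nabla d(0)$ are $O(\eta)$. Hence $\bz_{xx}(0)$ and $\bz_{xxy}(0)$ are $O(\eta)$, and
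\[
\sigma=\sigma_1y+O(|X|^2+\eta|X|),\qquad\sigma_1=\sigma_y(0).
\]
Define
\[
\xi_0=\Big(\frac x8,\ y\Big)-\frac{\sigma_1}8\,(x^2,\ xy).
\]
Then $\Pi\xi_0=0$, the function $\dv\xi_0=\frac98+O(|X|)$ is affine, and
\begin{equation}\label{eq:brackets}
\begin{aligned}
{}[\xi_0,E]&=\big(-\tfrac18+O(|X|)\big)E+O(|X|^2+\eta)\,\partial_y,\\
[\xi_0,\partial_y]&=\big(-1+O(|X|)\big)\partial_y.
\end{aligned}
\end{equation}
Let $\chi$ be adapted, equal to $1$ on $Q_{r/4}$ and supported in $Q_{r/2}$. Put $\xi=\chi\xi_0$, take $c$ from Lemma \ref{lem:cubic}, and test \eqref{eq:phi} with $M\vp=\xi\cdot\nabla\vp+c\vp$. Integration by parts gives
\begin{equation}\label{eq:quad}
\begin{gathered}
\int M\vp\,\dv(\A\nabla\vp)=\int\mathbb B(\nabla\vp,\nabla\vp)-\int\vp\,\A(\nabla\vp,\nabla c),\\
\mathbb B=\tfrac12\mathcal L_\xi\A+\big(\tfrac12\dv\xi-c\big)\A,
\end{gathered}
\end{equation}
where $\mathcal L_\xi$ is the Lie derivative of a contravariant tensor.

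On $Q_{r/4}$ we have $\frac12\dv\xi-c=\frac{15}{16}+O(r)$. Also $|X|^2+\eta\lesssim rk$, with a constant depending on $\mu$. So \eqref{eq:cofH}, \eqref{eq:A} and \eqref{eq:brackets} yield
\[
\mathbb B(\nabla\vp,\nabla\vp)=\frac{13}{16}H_{yy}(E\vp)^2+\frac1{H_{yy}}\Big(\frac{\xi_0\cdot\nabla d}2-\frac d{16}\Big)\vp_y^2+O(r)|\D\vp|^2.
\]
By \eqref{eq:d} there are $c_1,c_2,c_3>0$, with bounds that do not depend on $\mu$, such that
\[
\frac{\xi_0\cdot\nabla d}2-\frac d{16}=\frac1{16}\big(c_1x^2+15c_2\mu y^2+c_3\eta\big)+O(\sqrt\mu+r)\,k^2.
\]
The constant in the last error term is also independent of $\mu$. For $\mu\leq\mu_0$ and $r$ small we conclude that
\[
\mathbb B(\nabla\vp,\nabla\vp)\gtrsim|\D\vp|^2\quad\text{on }Q_{r/4}.
\]

On $Q_{r/2}$ we have $|\xi_0\cdot\nabla\vp|\lesssim r|E\vp|+r^2|\vp_y|$. The functions $\xi_0\cdot\nabla x/r$ and $\xi_0\cdot\nabla s/r^2$ are bounded, together with their derivatives in the variables $(x/r,s/r^2)$. With \eqref{eq:adapt} this gives
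\[
|\mathbb B(\nabla\vp,\nabla\vp)|\lesssim|\D\vp|^2,\qquad|c|\lesssim1,\qquad|\D c|\lesssim1/r.
\]
So the last integrand in \eqref{eq:quad} is $O(r^{-1}|\vp||\D\vp|)$. Moreover,
\[
|M\vp\;b\cdot\nabla\vp|\lesssim r|\D\vp|^2+|\vp||\D\vp|.
\]

We estimate the cubic term by Lemma \ref{lem:cubic}. On $Q_{r/4}$ we have $\Pi\xi=0$ and $D^2c=D^2\tau$, so $\Theta_1\lesssim k^2$ and $\Theta_2\lesssim k$. On $Q_{r/2}\setminus Q_{r/4}$ we have $\Theta_1+\Theta_2\lesssim r^{-6}$ and $k\gtrsim r^2$. By \eqref{eq:sup}, in both regions
\[
\Theta_1|\nabla\vp|^3+\Theta_2|\vp||\nabla\vp|^2\lesssim r|\D\vp|^2+|\vp||\D\vp|.
\]

Finally we estimate the source term. It is supported in $B_{C\delta}$, where $|R|\lesssim\delta^{m-2}$ and $|\xi|\lesssim\delta$. We apply H\"older's inequality, and then the Sobolev embedding into $L^{32}$ on a disc of radius comparable to $r^2$. Since $k\geq\delta^{1/32}$ and $r\geq\delta^{1/80}$,
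\begin{align*}
\Big|\int R\,M\vp\Big|&\lesssim\delta^{m-1/16}\big(\|\nabla\vp\|_{L^2(Q_{r/4})}+r^{-2}\|\vp\|_{L^2(Q_r)}\big)\\
&\lesssim\delta^{m-1/8}\big(\|\D\vp\|_{L^2(Q_{r/4})}+r^{N+1}\big).
\end{align*}
Collecting these estimates, and using \eqref{eq:ann} and Young's inequality, we obtain \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:improve}]
We use the compactness method familiar from Schauder theory. The number $\theta$ is fixed below, in terms of the constants of the case under consideration. It suffices to prove the conclusion for large $j$, along a subsequence of any sequence of admissible data with $r=r_j\to0$. We drop the index $j$. We use the rescaled variables $(x/r,s/r^2)$, which we again call $(x,s)$, and write $\hat Q_\rho=\{|x|<\rho,\ |s|<\rho^2\}$.

\emph{Step 1: The limit equation.} Let $\Psi$ be the function $r^{-N-1/2}\vp$ in the rescaled variables. By \eqref{eq:energy}, the functions $\Psi$, $\Psi_x$ and $(k/r)\Psi_s$ are bounded in $L^2(\hat Q_{1/4})$, and $k/r\geq|x|$. So a subsequence of $\Psi$ converges in $L^2(\hat Q_{1/4})$ to some $\Psi_\infty$. Indeed, Rellich's theorem applies away from $x=0$, and the bound on $\Psi_x$ prevents concentration near $x=0$. By \eqref{eq:d} we may assume that $d/r^2\to\gamma x^2$ uniformly, where $\gamma$ lies in a fixed compact subset of $(0,\infty)$. Also $k/r\lesssim|x|+o(1)$.

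We test \eqref{eq:phi} with an adapted function $\psi$ supported in $Q_{r/4}$. By \eqref{eq:cofH}, the main term is
\[
\int\cof H(\nabla\vp,\nabla\psi)=r^{N+3/2}\int\Big(\Psi_x\hat\psi_x+\frac d{r^2}\Psi_s\hat\psi_s\Big)\,dx\,ds.
\]
The last integral converges to $\int(\partial_x\Psi_\infty\,\hat\psi_x+\gamma x^2\partial_s\Psi_\infty\,\hat\psi_s)$. Near $x=0$ we use here that $|d|\lesssim k^2$.

All other terms are $o(r^{N+3/2})$. By \eqref{eq:A}, the remaining linear terms are bounded by
\[
C\|\D\vp\|_{L^1(Q_{r/4})}\lesssim r^{N+5/2}.
\]
The source term is $O(\delta^m)=O(r^{N+1}\delta^{1/8})=O(r^{N+2})$. The quadratic terms involving $P$ and $S$ carry a factor $k^2$, and are negligible by \eqref{eq:sup}. The last quadratic term is
\[
-\frac12\int D^2\psi(\nabla^\perp\vp,\nabla^\perp\vp),\qquad\nabla^\perp\vp=-\vp_yE+(E\vp)\,\partial_y.
\]
Where $\psi$ depends only on $s$, we have
\[
D^2\psi(E,E)=\psi_s\,(\partial_yH)(E,E)=\psi_s\,\partial_y(d/H_{yy})=O(k/r^2).
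\]
Elsewhere $k\gtrsim r$. So the integrand is $O(r^{-6}|\nabla\vp||\D\vp|)$, and this term is negligible by \eqref{eq:sup} as well.

Test functions that are independent of $x$ near $x=0$ are dense among all test functions, in the norm $\|\hat\psi_x\|_{L^2}+\|x\hat\psi_s\|_{L^2}$. Therefore
\begin{equation}\label{eq:grushin}
\partial_x^2\Psi_\infty+\gamma x^2\partial_s^2\Psi_\infty=0\quad\text{in }\hat Q_{1/4}.
\end{equation}
By H\"ormander's theorem \cite{Ho}, $\Psi_\infty$ is smooth with uniform interior bounds. Give $x$ the weight $1$ and $s$ the weight $2$, and let $q$ be the Taylor polynomial of $\Psi_\infty$ of weighted degree at most $N$. The operator in \eqref{eq:grushin} is homogeneous, so $q$ is again a solution. For small $\theta$,
\begin{equation}\label{eq:taylor}
\|\Psi_\infty-q\|_{L^2(\hat Q_{2\theta})}\leq C\theta^{N+5/2}.
\end{equation}

\emph{Step 2: The new parameter.} Define $a'=a+(a_1,a_2)$ by
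\begin{align*}
a_1(y)&=r^{N+1/2}q\big(0,H_{yy}(0)y/r^2\big),\\
a_2(y)&=r^{N-1/2}q_x\big(0,H_{yy}(0)y/r^2\big)+\sigma(0)\,\partial_ya_1(y).
\end{align*}
Then $|a'-a|\leq Cr^{1/2}$. Let $\Xi$ be the function $r^{-N-1/2}(\bz_{a'}-\bz_a)$ in the rescaled variables. Its Cauchy data on $x=0$ converge to those of $q$. It solves \eqref{eq:phi}, for the metric without the bump and with $R=0$. In the rescaled variables, \eqref{eq:A} and \eqref{eq:d} show that this equation reads
\[
\Xi_{xx}+\gamma x^2\Xi_{ss}=\mathcal E(x,s,\nabla\Xi,D^2\Xi),
\]
where $\mathcal E$ is a quadratic polynomial in $(\nabla\Xi,D^2\Xi)$ whose coefficients tend to $0$. They tend to $0$ also on bounded complex sets, because before rescaling they obey uniform analytic bounds. By the Cauchy--Kovalevskaya theorem, $\Xi\to q$ uniformly on a neighborhood of $0$ that does not depend on $\theta$.

Now take $\theta$ so small that this neighborhood contains $\hat Q_{2\theta}$. For large $j$ we have $Q_{\theta r}(a')\subset Q_{2\theta r}(a)$, and \eqref{eq:taylor} gives
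\[
\|z-\bz_{a'}\|_{L^2(Q_{\theta r}(a'))}\leq Cr^{N+2}\big(\theta^{N+5/2}+o(1)\big).
\]
We fix $\theta$ with $C\theta^{1/2}\leq1/2$. For large $j$ the right hand side is less than $(\theta r)^{N+2}$, so $u$ is $(\theta r,a')$-regular.
\end{proof}

\end{document}
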